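\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Cs}{\mathcal{C}}
\newcommand{\Gs}{\mathcal{G}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Us}{\mathcal{U}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Isom}{Isom}

\begin{document}

\title{Spaces of contact structures on elliptic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

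\begin{abstract}
We show that the space of universally tight positive contact structures
on an oriented elliptic $3$-manifold is weakly homotopy equivalent to its
subspace of linear structures, which is the fixed set of an action of the
fundamental group on $\RP^2$. As a consequence, the contactomorphism group
of a linear structure is weakly homotopy equivalent to its subgroup of
isometries.

The main tool is a procedure for destabilising transverse Hopf fibres in
families.
\end{abstract}

\maketitle

Let $M$ be an oriented $3$-manifold. A positive contact structure on $M$
is a plane field that is locally the kernel of a $1$-form $\alpha$ with
$\alpha\wedge d\alpha>0$. It need not be co-orientable. It is
\emph{universally tight} if its lift to the universal cover contains no
overtwisted disc.

Suppose that $M=S^3/G$ is elliptic, so that $G\subset SO(4)$ is finite and
acts freely. The images of the standard contact structure on $S^3$ under
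$SO(4)$ form a projective plane. The group $SO(4)=(SU(2)\times SU(2))/\pm1$
acts on this plane through the projection $\rho\colon SO(4)\to SO(3)$ to
its second factor. The fixed points of $\rho(G)$ descend to universally
tight structures on $M$, which we call \emph{linear}. Gadgil~\cite{Ga}
proved that $M$ has a universally tight positive contact structure exactly
when it has a linear one.

Thus the space of universally tight structures and the space of linear
ones are empty together. Our main result is that they always have the same
weak homotopy type.

\begin{theorem}\label{T:main}
For every elliptic $3$-manifold $M=S^3/G$, the inclusion of the space
$(\RP^2)^{\rho(G)}$ of linear contact structures in the space of all
universally tight positive contact structures on $M$ is a weak homotopy
equivalence.
\end{theorem}

The fixed sets are as follows.
\begin{center}
\begin{tabular}{l|l}
$\rho(G)$ & $(\RP^2)^{\rho(G)}$\\ \hline
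trivial & $\RP^2$\\
of order $2$ & a point and a circle\\
$\Z/2\times\Z/2$ & three points\\
any other cyclic or dihedral group & a point\\
tetrahedral, octahedral or icosahedral & empty
\end{tabular}
\end{center}

In particular, every universally tight structure is isotopic to a linear
one. Combining Theorem~\ref{T:main} with the generalised Smale conjecture,
which is now a theorem \cite{Ha2,HKMR,BK1,BK2}, we obtain the contact
analogue of that conjecture.

\begin{theorem}\label{T:cont}
Let $\xi$ be a linear contact structure on an elliptic $3$-manifold $M$.
The inclusion of the group $\Isom(M,\xi)$ of isometries preserving $\xi$
in the group $\Cont(M,\xi)$ of all diffeomorphisms preserving $\xi$ is a
weak homotopy equivalence.
\end{theorem}

For example, the contactomorphism group of the Poincar\'e homology sphere
is weakly equivalent to $O(2)$. The group of co-orientation preserving
contactomorphisms of the standard $\RP^3$ is weakly equivalent to
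$U(2)/\pm1$.

The case $M=S^3$ is due to Eliashberg and Mishachev~\cite{EM}, and we use
it. Isotopy classes of co-oriented tight structures were determined for
lens spaces by Giroux~\cite{Gi2} and Honda~\cite{Ho}; for other elliptic
manifolds see \cite{Wu,GLS,Gh}. Min~\cite{Mi} computed the contact mapping
class groups of the standard lens spaces. Fern\'andez, Mart\'inez-Aguinaga
and Presas~\cite{FMP} found the homotopy types of the contactomorphism
groups of standard handlebodies, of $S^1\times S^2$, and of Legendrian
circle bundles over surfaces with boundary. Their theorem on convex discs
is our other main input. As far as we know, the homotopy types in
Theorems~\ref{T:main} and~\ref{T:cont} were previously known only for
$S^3$, apart from the cases where the space is empty.

The proof uses a Hopf fibration of $M$. We deform any family of contact
structures until each member has a transverse fibre with the largest
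possible self-linking number. The structures with a positively transverse
fibre of this kind form a contractible space, and so do those with a
negatively transverse one. The whole space is therefore a suspension, and
the symmetries of $M$ determine which suspension it is.

\begin{remark}
We do not treat actions with fixed points, or tight structures whose
universal cover is overtwisted.
\end{remark}

\section{Preliminaries}

We use convex surface theory freely; see \cite{Gi1,Ho,EH}. Throughout,
\emph{equivalence} means weak homotopy equivalence and \emph{contractible}
means weakly contractible.

\subsection{Defects}

By the Bennequin inequality, a transverse unknot in a tight manifold has
self-linking number $-1-2d$ for an integer $d\geq0$. We call $d$ its
\emph{defect}. When the contact structure is co-oriented, an oriented
transverse curve is either \emph{positive} or \emph{negative}.

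The positive and negative push-offs of an oriented Legendrian unknot $L$
have self-linking numbers $\tb\mp\rot$. Let $d_\pm(L)$ be their defects. If
$L$ bounds a convex disc, the dividing arcs cut the disc into $d_+(L)+1$
positive regions and $d_-(L)+1$ negative regions. A region adjacent to only
one arc will be called a \emph{lobe}. If there are at least two arcs, every
lobe gives a bypass for $L$.

\subsection{Families of contact structures}

Families are parametrised by a compact polyhedron $K$, of dimension $N$.
For an open set $O$, let $\Cs(\xi,O)$ be the space of contact structures
obtained from $\xi$ by isotopies with compact support in $O$. The members
of a family in $\Cs(\xi,O)$ are required to agree with $\xi$ outside a
common compact subset of $O$. By Gray's theorem, deformations in this space
are induced by isotopies.

We need the following two results.

\begin{theorem}\label{T:input}\leavevmode
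\begin{enumerate}
\item \textup{(\cite{EM}; see \cite[Corollary 4.1.4]{FMP}.)} The tight
contact structures on a $3$-ball that agree with a given one near the
boundary form a contractible space.
\item \textup{(\cite[Theorem 1.2.1]{FMP}.)} Let $D$ be a convex disc in a
tight $3$-manifold, with Legendrian boundary satisfying $\tb+|\rot|=-1$.
Consider the embeddings of a disc that agree with $D$ near the boundary.
The inclusion of those that induce the same characteristic foliation as $D$
is an equivalence.
\end{enumerate}
\end{theorem}

To show that an inclusion $\Gs\subset\Cs$ is an equivalence, we take a
family over a disc $K$ that lies in $\Gs$ over $K_0=\del K$. We then deform
it into $\Gs$, keeping it in $\Gs$ over $K_0$. We also use the following
fact~\cite{Mc}. If $\Cs$ has an open cover such that $\Gs\cap U\subset U$
is an equivalence for every finite intersection $U$ of members, then
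$\Gs\subset\Cs$ is an equivalence.

\begin{lemma}\label{L:colour}
Given open covers $\Us_0,\dots,\Us_N$ of $K$, there is a finite open cover
$\{U_j\}$, coloured by $0,\dots,N$, such that sets of the same colour are
disjoint and a set of colour $i$ lies in a member of $\Us_i$.
\end{lemma}
\begin{proof}
Take a fine triangulation. Use the open stars of the vertices of its
barycentric subdivision, coloured by the dimension of the corresponding
simplex.
\end{proof}

We apply this as follows, in the spirit of Hatcher's treatment of families
of surfaces~\cite{Ha1}. Let $\xi_k$, $k\in K$, be a family, and choose
$N+1$ disjoint open subsets of the manifold, called \emph{bands}. Suppose
that, for each $k$ and each band, some property can be arranged for all
parameters near $k$ by isotopies supported in that band.
Lemma~\ref{L:colour} gives sets $U_j$, each with a band and such an
isotopy. Choose closed sets $K_j\subset U_j$ covering $K$, and cut off the
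$j$th isotopy by a function supported in $U_j$ and equal to $1$ on $K_j$.
The cut-off isotopies do not interfere with one another, and we perform
them all.

We call this process \emph{patching}, and say that $j$ is \emph{active} at
$k$ if $k\in K_j$. Every $k$ has an active index. Distinct active indices
have distinct bands, and the property holds in each of these bands. An
index that is not active at $k$ is not active near $k$.

The next lemma is a form of Uspenskij's selection theorem~\cite{Us}.

\begin{lemma}\label{L:select}
Let $\Gs$ be an open set of contact structures, and let $\xi_k$ be a family
lying in $\Gs$ over a closed set $K_0\subset K$. Let $O_k$ be open sets
with $O_k\subset O_{k'}$ for all $k'$ near $k$. Suppose that
$\Gs\cap\Cs(\xi_k,O_k)\subset\Cs(\xi_k,O_k)$ is an equivalence for every
$k$. Then the family can be deformed into $\Gs$, relative to $K_0$, with
$\xi_k$ staying in $\Cs(\xi_k,O_k)$.
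\end{lemma}
\begin{proof}
For $k\notin K_0$ let $\Phi_k$ be the space of isotopies supported in $O_k$
that move $\xi_k$ into $\Gs$. By Gray's theorem it is equivalent to the
homotopy fibre of the inclusion, so it is contractible. For $k\in K_0$ let
$\Phi_k$ consist of the constant isotopy. In both cases a compact family in
$\Phi_k$ lies in $\Phi_{k'}$ for all $k'$ near $k$.

We construct finite open covers $\Us_0,\dots,\Us_N$ in turn. Each member
$U$ comes with a simplicial cone $Q_U$ and a map
$Q_U\to\bigcap_{k\in\overline U}\Phi_k$. Given $k$, take the union of the
cones $Q_{U'}$ from earlier stages with $k\in\overline{U'}$. Form the cone
on this union, and extend the map into $\Phi_k$ over it. Choose $U\ni k$ so
small that the extension takes values in $\Phi_{k'}$ for all
$k'\in\overline U$, and that $\overline U$ meets no other earlier
$\overline{U'}$. Finitely many such $U$ make up the next cover.

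If members of different covers have a common point, then their cone points
span a simplex in the cone of the latest one. So a partition of unity for
the cover of Lemma~\ref{L:colour} gives a continuous choice of an element
of $\Phi_k$.
\end{proof}

\section{Elliptic $3$-manifolds}

\subsection{Linear contact structures}

Regard $S^3$ as the unit quaternions. An element of $SO(4)$ has the form
$g(q)=lqr^{-1}$, and $\rho(g)$ acts on the imaginary quaternions $\R^3$ by
$u\mapsto rur^{-1}$. For a unit vector $u\in\R^3$, let $\xi_u$ be the plane
field orthogonal to, and co-oriented by, the vector field $q\mapsto qu$. We
orient $S^3$ so that these contact structures are positive. Then
$g_*\xi_u=\xi_{\rho(g)u}$.

For a homomorphism $\eps\colon G\to\{\pm1\}$, let $\Cs_\eps$ be the space
of co-oriented tight positive contact structures on $S^3$ with
$g_*\xi=\eps(g)\xi$ for all $g\in G$. Here the sign refers to the
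co-orientation. Put
$$V_\eps=\{u\in\R^3:\rho(g)u=\eps(g)u\text{ for all }g\in G\},$$
and let $S(V_\eps)$ be its unit sphere. We shall prove the following.

\begin{theorem}\label{T:char}
The map $S(V_\eps)\to\Cs_\eps$, $u\mapsto\xi_u$, is an equivalence.
\end{theorem}

\subsection{The Hopf fibration}

Until the end of Section~\ref{S:destab} we assume that $V_\eps\neq0$, and
we fix $u_0\in S(V_\eps)$. The oriented circles $qe^{tu_0}$ form a Hopf
fibration of $S^3$, which descends to a Seifert fibration
$\pi\colon M\to B$. Since $G$ acts freely, $B$ has no mirror points. So $B$
is one of the following (see~\cite{Sc}): a sphere with at most two cone
points; a sphere with cone points of orders $(2,2,\nu)$; a sphere with cone
points of orders $(2,3,\nu)$, where $\nu\in\{3,4,5\}$; or a projective
plane with at most one cone point.

We regard elements of $\Cs_\eps$ as contact structures on $M$. By a
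\emph{fibre} we mean a regular fibre. The sign and the defect of a
transverse fibre are those of a lift to $S^3$. They do not depend on the
lift, because $G$ acts by $\eps$ both on the orientation of the Hopf
circles and on the co-orientation. The fibres of $\xi_{u_0}$ are positive
and have defect $0$.

A \emph{vertical solid torus} is the preimage of a closed disc in $B$ that
has no cone point except possibly its centre. Its lifts to $S^3$ are
unknotted solid tori.

\section{Convex tori}\label{S:tori}

Let $W$ be an unknotted solid torus in the tight $S^3$, with convex
boundary $T$ and dividing set $\Gamma$. Let $\mu$ and $\lambda$ be the
meridians of $W$ and of its complement, oriented so that $f=\mu+\lambda$ is
the class of a Hopf circle. We recall some facts from \cite{Ho} and
\cite[Section 4]{EH}.

The dividing curves have negative slope. That is, $\mu$ and $\lambda$ cross
them in the same direction, with minimal intersection numbers $2m>0$ and
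$2l>0$, say. The ratio $l/m$ does not decrease when $W$ is replaced by a
smaller concentric solid torus.

Let $n_\pm$, $p_\pm$ and $a_\pm$ be the numbers $d_\pm$ for Legendrian
ruling curves in the classes $\mu$, $\lambda$ and $f$ respectively. The
rotation number of a ruling curve or Legendrian divide is linear in its
homology class. In the class $x\mu+y\lambda$ it is
\begin{equation}\label{E:rot}
x(n_+-n_-)+y(p_+-p_-).
\end{equation}
The three ruling curves have $\tb=-m$, $-l$ and $1-m-l$. Hence
\begin{equation}\label{E:add}
m=n_++n_-+1,\qquad l=p_++p_-+1,\qquad a_\pm=n_\pm+p_\pm.
\end{equation}

For a solid torus in $M$ isotopic to a vertical one, these invariants are
those of a lift. Every neighbourhood of its boundary contains transverse
meridians of defects $n_\pm$, and transverse curves isotopic to fibres of
defects $a_\pm$, with the indicated signs.

Write the contact structure on an invariant neighbourhood $T\times\R$ as
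$\ker(\beta+h\,dt)$, so that $\Gamma=\{h=0\}$. Call an oriented simple
closed curve $c\subset T$, in one of the classes $\mu,\lambda,f$,
\emph{admissible} if $\beta(\dot c)>0$ at every point of $c\cap\Gamma$. We
allow $c$ to run along $\Gamma$. A curve transverse to $\Gamma$ can be made
admissible by a small isotopy that keeps it transverse.

Since $h$ takes both signs on $c$, there are positively transverse graphs
over an admissible curve $c$, and they form a convex set. Their common
defect $d_+(c)$ is unchanged by isotopies through admissible curves. If $c$
is transverse to $\Gamma$, it is the defect of the positive push-off of the
Legendrian realisation of $c$.

\begin{lemma}\label{L:min}
If $c$ is admissible, then $d_+(c)$ is at least $n_+$, $p_+$ or $a_+$,
according to the class of $c$. Equality holds if $c$ meets $\Gamma$
minimally. In particular, these numbers are lower bounds for the defects of
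positive transverse curves lying on $T$. The same holds with the signs
reversed.
\end{lemma}
\begin{proof}
Perturb $c$ to be transverse to $\Gamma$. Removing a bigon destabilises its
Legendrian realisation, and so does not increase $d_+$. When no bigons
remain, $c$ is realised by a ruling curve. A positive transverse curve on
$T$ is admissible, and is a graph over itself.
\end{proof}

\begin{lemma}\label{L:lobe}
If $a_-\geq a_+$, then every convex meridian disc of $W$ bounded by a
ruling curve has a negative lobe.
\end{lemma}
\begin{proof}
Otherwise each of the $n_-+1$ negative regions is adjacent to at least two
of the $m$ arcs, so $n_+>n_-$. Then \eqref{E:add} gives $p_->p_+$.

Let $(m_0,l_0)$ be the primitive vector proportional to $(m,l)$. A
Legendrian divide has class $m_0\lambda-l_0\mu$, and by \eqref{E:rot} it
has $|\rot|\geq m_0+l_0$. However, it is a negative $(m_0,l_0)$ torus knot
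with $\tb=-m_0l_0$. Such a knot has $|\rot|\leq|m_0-l_0|$, by the
classification of Etnyre and Honda~\cite[Section 4]{EH}, or by the
Bennequin inequality if it is unknotted. This is a contradiction.
\end{proof}

We mark the invariants of a second solid torus $W'$ with primes.

\begin{lemma}\label{L:nested}
Let $W'$ be a concentric solid torus with convex boundary in the interior
of $W$, and let $s$ be a sign. If $a_s'<a_s$, then $n_s'<n_s$.
\end{lemma}
\begin{proof}
Let $L$ be a Legendrian divide on $\del W$ of class $m_0\lambda-l_0\mu$.
Let $L'$ be a parallel Legendrian curve on $\del W'$ that meets the
dividing set minimally. It does so in $2t$ points, where
$t=m_0l'-l_0m'\geq0$.

The dividing set of a convex annulus between $L$ and $L'$ consists of
essential closed curves and $t$ arcs with ends on $L'$. Hence
$|\rot(L')-\rot(L)|\leq t$. By \eqref{E:rot}, \eqref{E:add} and
$m_0l=l_0m$, this says that
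$$m_0(p_s'-p_s)\geq l_0(n_s'-n_s)\qquad\text{for both signs }s.$$
So $n_s'\geq n_s$ implies $p_s'\geq p_s$, and hence $a_s'\geq a_s$.
\end{proof}

The next lemma controls the effect of attaching many bypasses at once.

\begin{lemma}\label{L:bypass}
Suppose that $m\geq2$ and that $T$ is ruled by meridians. Let
$D_1,\dots,D_r$ be disjoint convex meridian discs bounded by ruling curves,
and suppose that $D_1$ has a negative lobe. For each $j$ let
$b_j\subset D_j$ be the bypass given by some lobe, of either sign. Let $W'$
be obtained from $W$ by removing a thin neighbourhood of
$T\cup b_1\cup\dots\cup b_r$ with convex boundary. Then
$$m'<m,\qquad n_+'\leq n_+,\qquad p_+'\leq p_+.$$
\end{lemma}
\begin{proof}
The torus $\del W'$ is a parallel copy of $T$, changed by the bypass move
near each attaching arc. After the move, $\del D_1$ meets the dividing set
in $2m-2$ points, so $m'<m$. An admissible curve that avoids the attaching
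arcs and is transverse to $\Gamma$ has the same value of $d_+$ on both
tori. Applying this to a meridian and using Lemma~\ref{L:min}, we get
$n_+'\leq n_+$. It remains to find such a curve in the class $\lambda$ with
$d_+=p_+$.

Call the direction of $\lambda$ upwards. Cut along $\del D_1$, the dividing
set $\Gamma$ consists of $2m$ strands running upwards. Along each $\del D_j$
the strands meet positive and negative regions of $D_j$ alternately. A
strand meets positive regions exactly when it is positively transverse in
the upward direction, and we then call the strand positive. The attaching
arc of $b_j$ crosses the strand that meets its lobe, and ends on the two
neighbouring strands.

We claim that some positive strand meets no lobe of any $D_j$. Let $\gamma$
be the strand meeting the negative lobe of $D_1$. Consider the ball that
runs upwards from $D_1$ to $D_j$, where $j\neq1$, and round its edges. The
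lobe is a positive region of the boundary sphere, since the orientation of
$D_1$ is reversed there. It joins one of the two strips of $T$ adjacent to
$\gamma$, independently of $j$. Let $\gamma'$ be the other side of this
strip; it is a positive strand. At the top, the strip joins the positive
region of $D_j$ that meets $\gamma'$.

If that region were a lobe, then the strip and the two lobes would form a
whole positive region of the sphere. But by tightness the sphere has only
one positive region, and this contains $m\geq2$ strips. So $\gamma'$ meets
no lobe of $D_j$. It meets no lobe of $D_1$ either, since adjacent regions
cannot both be lobes when $m\geq2$. This proves the claim.

Let $c$ start just below $D_1$, follow $\gamma'$ upwards for one full turn,
and then close up in the class $\lambda$ inside a thin annulus just below
$D_1$, crossing $\Gamma$ monotonically. We can take $c$ to be admissible.
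Every sufficiently $C^1$-small perturbation of $c$ is then admissible, with
the same value of $d_+$. One such perturbation meets $\Gamma$ minimally, so
this value is $p_+$. By the claim, an attaching arc that meets $\gamma'$
ends there. So another perturbation, transverse to $\Gamma$, passes each
attaching arc on the free side. This is the required curve.
\end{proof}

The lemma applies also to a solid torus in $M$, on lifting all the discs
and bypasses to one of its lifts.

\section{Horizontal contact structures}\label{S:hor}

Call a positive contact structure \emph{horizontal} if all Hopf circles are
positively transverse to it. Let $\Hs$ be the space of horizontal
structures on $S^3$ with $g_*\xi=\eps(g)\xi$ for all $g\in G$. We view
these as connections on $\pi$, as in~\cite{Gi3}.

\subsection{Solid tori}

On the boundary of a vertical solid torus $W$, a horizontal structure
induces a foliation transverse to the fibres. Call this foliation
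\emph{fillable} if meridians and fibres cross its asymptotic direction in
the same sense. This is a strict inequality between the translation number
of the holonomy and a fraction whose denominator is the order of the
central point.

\begin{lemma}\label{L:fill}
A germ of a horizontal structure along $\del W$ extends horizontally over
$W$ if and only if its foliation is fillable. The extensions form a
contractible space. For a family of fillable germs they can be chosen
continuously, extending a given choice over a subpolyhedron. Every
extension is tight, and $\del W$ carries a positive meridian that has
defect $0$ in it.
\end{lemma}
\begin{proof}
We work equivariantly in a lift $D^2\times S^1$, with polar coordinates
$(r,\varphi)$ on $D^2$. Given a horizontal structure, parallel transport
along radii extends the angle on the central circle to a function
$\vartheta$. The structure is then the kernel of
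$$\omega+r^2\kappa\,d\varphi,\qquad\text{where }\omega=d\vartheta.$$
In the coordinates $(r,\varphi,\vartheta)$ the contact condition says that
$\kappa>0$ and $\del_r(r^2\kappa)>0$ for $r>0$. Conversely, such a pair
$(\omega,\kappa)$ defines a horizontal structure. Here $\omega$ can be any
invariant closed form that is positive on the fibres and standard on the
central circle.

Now prescribe the germ. Then $\omega$ must vanish on the Legendrian lifts
of the radii near $\del W$. It must also be negative on the Legendrian lift
of $\del_\varphi$ along $\del W$. These conditions are convex, and they
imply fillability. Conversely, averaging the fibre coordinate along long
segments of leaves gives fibred coordinates on $\del W$ in which the
foliation is uniformly close to a linear one. If the foliation is fillable,
a constant form in these coordinates has the required signs, and it extends
over $W$ by interpolation.

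Given $\omega$, the germ prescribes $\kappa$ near $\del W$, and the
possible $\kappa$ form a non-empty convex set. Partitions of unity now give
the assertions on contractibility and on families. Finally,
$(z,\vartheta)\mapsto(\sqrt\kappa\,z,\vartheta)$ embeds the lift of $W$ in
the standard tight $\R^2\times S^1$. The boundary circles
$\vartheta=\mathrm{const}$ have self-linking number $-1$.
\end{proof}

\begin{lemma}\label{L:pure}
Let $\xi\in\Cs_\eps$ be horizontal near the convex boundary of a vertical
solid torus $W$ with $n_+=0$. Then $\Cs(\xi,W^\circ)$ is contractible, and
so is its subspace of structures that are horizontal on $W$.
\end{lemma}
\begin{proof}
By Giroux flexibility in a collar, we may use a meridian disc $D$ bounded
by a ruling curve. A convex such disc has only one positive region. So its
dividing set is determined, and $\del D$ has $\tb+|\rot|=-1$. Cutting along
$D$ and using Theorem~\ref{T:input}(1), we see that all tight structures
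with the given germ and with $n_+=0$ lie in $\Cs(\xi,W^\circ)$.

The groups of diffeomorphisms and of contactomorphisms of $W$ relative to
the boundary fibre over the two embedding spaces of
Theorem~\ref{T:input}(2). The fibres are the corresponding groups for a
ball, which are equivalent by Theorem~\ref{T:input}(1). So the inclusion of
the two groups for $W$ is an equivalence. By Gray's theorem,
$\Cs(\xi,W^\circ)$ is contractible.

The closed leaves on $\del W$ are parallel to the dividing curves, so the
foliation is fillable. By Lemma~\ref{L:fill} the horizontal extensions form
a contractible space. They are tight, and by Lemma~\ref{L:min} they have
$n_+=0$. So they all lie in $\Cs(\xi,W^\circ)$.
\end{proof}

\subsection{The space of horizontal structures}

\begin{proposition}\label{P:hor}
The space $\Hs$ is contractible. In particular, its elements are tight, and
their fibres have defect $0$.
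\end{proposition}
\begin{proof}
The second assertion follows from the first, since $\xi_{u_0}\in\Hs$.

If $B$ is a sphere, let $Z\subset B$ consist of two disjoint discs
$\Delta_1,\Delta_2$ joined by an arc $e$. We centre the discs at points of
orders $(\nu,1)$, $(2,2)$ or $(2,3)$, according to the type of $B$. If $B$
is a projective plane, let $Z$ consist of a disc $\Delta_1$ without cone
points and an arc $e$ that forms a one-sided loop with it. In all cases we
take $e$ to be radial at its ends, and $B\setminus Z$ is an open disc with
at most one cone point.

Call a germ of a horizontal structure over $Z$ fillable if its holonomy
around $Z$ satisfies the fillability inequality for the disc $B\setminus
Z$. This condition is open, so it passes to nearby circles. It holds for
elements of $\Hs$, because their holonomy around a disc increases with the
disc. By Lemma~\ref{L:fill}, it suffices to show that the space of fillable
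germs is contractible.

Up to contractible choices, a germ is determined by the pairs
$(\omega_i,\kappa_i)$ over the discs and by the connection over $e$.
Indeed, in a gauge where the lifts of the normal direction are constant,
the contact condition prescribes only the sign of a normal derivative.
Multiplying the $\kappa_i$ by $t\in(0,1]$ preserves fillability. As
$t\to0$, the holonomy tends monotonically to that of the \emph{flat data},
which consist of the forms $\omega_i$ and the connection over $e$. So the
space of fillable germs is equivalent to the space of flat data with
fillable holonomy. The space of all flat data is contractible, and the flat
data of $\xi_{u_0}$ are fillable.

For orders $(\nu,1)$ the flat holonomy is periodic. For $(2,2)$ it is a
product of two involutions, and so is conjugate to its inverse. For the
projective plane it is the square of an orientation reversing map, and so
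has a fixed point. In these cases the translation number takes values in a
discrete set, so it is constant, and all flat data are fillable.

There remains the case $(2,3)$. Use $\omega_2$ to identify a fibre with
$\R/\Z$, and let $z$ be the translation of $\R$ by $1$. Up to conjugation,
inversion and powers of $z$, the holonomy is
$$\sigma_1=y^{-1}x,\qquad\text{where }x^2=y^3=z$$
and $y$ is the translation by $1/3$. For given $x$ the remaining choices
form a contractible space, because the smooth positive $x$-invariant
probability measures form a convex set. Let $\tau$ be the translation
number of $\sigma_1$. It equals $1/6$ when $x$ and $y$ commute, as they do
for $\xi_{u_0}$. Fillability says that $\tau$ lies on the same side as
$1/6$ of a certain reduced fraction with denominator $3$, $4$ or $5$.

We show that $0\leq\tau\leq1/5$. This is a case of known results on
rotation numbers of products (see~\cite{JN}), but we need the proof. Put
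$\sigma_2=xy^{-1}$. Conjugation by $x$ interchanges $\sigma_1$ and
$\sigma_2$, and
$$y\sigma_1y^{-1}=\sigma_2,\qquad\sigma_1\sigma_2=y,\qquad
(\sigma_1^2\sigma_2)^2=z.$$
If $\tau<0$, then both $\sigma_i$ move every point backwards, and so does
$y$. This is absurd.

Let $E_i=\{t\in\R:\sigma_i^5t\geq t+1\}$, a set invariant under $\sigma_i$.
If $t\in E_1$, then $\tau>0$, so $\sigma_2$ moves every point forwards. If
also $\sigma_2t\geq\sigma_1t$, then
$$t+1=\sigma_1^2\sigma_2\sigma_1^2\sigma_2t\geq
\sigma_1^2\sigma_2\sigma_1^3t>\sigma_1^5t\geq t+1,$$
a contradiction. Thus $\sigma_2<\sigma_1$ on $E_1$, and by symmetry
$\sigma_1<\sigma_2$ on $E_2$. In particular $E_1$ and $E_2$ are disjoint,
so $\tau\leq1/5$. Since $E_2=yE_1$, the two inequalities can be written as
\begin{equation}\label{E:above}
x>yxy^{-1}\quad\text{and}\quad x>y^{-1}xy\qquad\text{on }E_1.
\end{equation}

It follows that all flat data are fillable unless the fraction is $1/5$. In
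that case fillability means that $E_1$ is empty. Write the graph of $x$ as
$$\{(w-v(w)/2,\;w+v(w)/2):w\in\R\}.$$
The conditions on $x$ become $|v'|<2$ and $v(w+1/2)=1-v(w)$, so the maps
$x$ form a convex set. Conjugation by $y$ translates $w$ by $1/3$. Let
$\bar x$ be the average of the three conjugates of $x$ by powers of $y$,
and put $x_s=(1-s)x+s\bar x$, using this convex structure. The average of
the conjugates of $x_s$ is again $\bar x$.

Suppose that the set $E_1$ of $x_s$ is non-empty. By \eqref{E:above}, over
this set the graph of $x_s$ lies strictly above that of $\bar x$. So $s<1$,
and $x\geq x_s$ on this set. The set is invariant under $y^{-1}x_s$, and so
it is contained in the set $E_1$ of $x$.

Thus $x_s$ is fillable whenever $x$ is. The fillable maps therefore
deformation retract onto the convex set of maps commuting with $y$.
\end{proof}

\subsection{Making structures horizontal}

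\begin{lemma}\label{L:annulus}
Let $A$ be the preimage of an arc of regular points in $B$. Suppose that
its boundary fibres $F_0,F_1$ are positive with defect $\delta$ for
$\xi\in\Cs_\eps$. After an isotopy supported in an arbitrarily thin
neighbourhood of $A$, and away from $\del A$, either all fibres in $A$ are
positive, or some fibre in $A$ is positive with defect less than $\delta$.
\end{lemma}
\begin{proof}
Orient $A$ so that its characteristic foliation enters along $F_0$ and
leaves along $F_1$. There are no closed leaves: a contractible one would
bound an overtwisted disc, and an essential one would lift to an unknot
with $\tb=1$. Make the foliation Morse--Smale. Using the elimination
lemma~\cite{Gi1}, cancel pairs of elliptic and hyperbolic points of the
same sign joined by a separatrix for as long as possible.

If no hyperbolic point remains, then there are no singular points, and
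every leaf crosses $A$. So $A$ is foliated by positive transverse circles,
which we can isotope to be the fibres.

Suppose that a positive hyperbolic point remains. Both of its incoming
separatrices come from $F_0$. A thin neighbourhood of $F_0$ and these
separatrices has two further boundary curves, transverse to the foliation.
One is an essential positive curve $F$. The other bounds a disc, which the
foliation enters.

Let $\iota$ count positive elliptic points minus positive hyperbolic
points. The Bennequin inequality gives $\iota\leq0$ on the disc. Hence
$\iota\leq-1$ on the annulus between $F_0$ and $F$. The self-linking
numbers of the lifts of $F$ and $F_0$ differ by a positive multiple of
$-2\iota$. So $F$ has defect less than $\delta$, and we isotope it to be a
fibre. A negative hyperbolic point is treated in the same way, using $F_1$.
\end{proof}

For a non-empty finite set $S$ of regular points of $B$, let
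$U_S^\delta\subset\Cs_\eps$ be the open set of structures for which all
fibres over $S$ are positive with defect $\delta$.

Let $\xi_k$ be a family in $U_S^\delta$. Choose a cell decomposition of $B$
with vertex set $S$, whose edges miss the cone points, and whose faces each
contain at most one cone point. Let $\Lambda_0,\dots,\Lambda_N$ be parallel
copies of its $1$-skeleton, meeting only in $S$. Over some neighbourhood of
$S$, independent of $k$, all fibres are positive with defect $\delta$. As
the $i$th band take the preimage of a thin neighbourhood of the part of
$\Lambda_i$ outside a smaller neighbourhood of $S$. Both alternatives in
Lemma~\ref{L:annulus} are open conditions, so patching gives the following.

\begin{lemma}\label{L:graph}
The family can be deformed in $U_S^\delta$ so that, for each $k$ and each
graph $\Lambda_i$ active at $k$, either $\xi_k$ is horizontal over
$\Lambda_i$, or some fibre over $\Lambda_i$ is positive with defect less
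than $\delta$. The deformation can be supported away from any given finite
set of fibres not lying over $S$.\qed
\end{lemma}

Let $O_k$ be the complement of the preimage of the graphs active at $k$.
Then $O_k\subset O_{k'}$ for $k'$ near $k$. Each component of $O_k$ is
exhausted by vertical solid tori.

Suppose that $\xi_k$ is horizontal over all the active graphs. Then it is
horizontal outside any large enough one of these solid tori in each
component. A $C^\infty$-small isotopy makes the boundary of such a solid
torus convex, and by Lemma~\ref{L:min} it then has $a_+\leq\delta$.

Let $\Cs^+$ and $\Cs^-$ be the open subsets of $\Cs_\eps$ of structures
that have a positive, respectively negative, fibre of defect $0$.

\begin{proposition}\label{P:poles}
The spaces $\Cs^+$ and $\Cs^-$ are contractible.
\end{proposition}
\begin{proof}
Reversing co-orientations interchanges them, so consider $\Cs^+$. It is
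covered by open sets whose finite intersections are the sets $U_S^0$. It
suffices to show that each of these is contractible.

Apply Lemma~\ref{L:graph} to a family in $U_S^0$. Since defects are
non-negative, $\xi_k$ is horizontal over all active graphs. The solid tori
just described have $a_+=0$, and so $n_+=0$. By Lemma~\ref{L:pure}, the
inclusion $\Hs\cap\Cs(\xi_k,O_k)\subset\Cs(\xi_k,O_k)$ is an equivalence.
Lemma~\ref{L:select} now deforms the family, within $U_S^0$, into $\Hs$. By
Proposition~\ref{P:hor}, $\Hs$ is a contractible subspace of $U_S^0$.
\end{proof}

\section{Destabilising fibres}\label{S:destab}

Fix integers $1\leq\delta\leq\delta'$. Call a fibre \emph{good} if it is
positive with defect less than $\delta$, or negative with defect less than
$\delta'$. For an open union of fibres $V$, let $\Gs_V$ be the open set of
structures that have a good fibre in $V$.

Let $O\supset V$ be open. We say that $(O,V)$ is \emph{ample} for $\xi$ if
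$\Gs_V\cap\Cs(\xi,O)\subset\Cs(\xi,O)$ is an equivalence. A vertical solid
torus $W$ is ample if $(W^\circ,W^\circ)$ is.

\begin{lemma}\label{L:exhaust}
Suppose that for all compact sets $X\subset O$ and $Y\subset V$ there are a
vertical solid torus $W_1\subset V$ and an isotopy $\psi_t$ supported in
$O\setminus Y$, such that $X\subset\psi_1(W_1^\circ)$ and $W_1$ is ample
for $\psi_1^*\xi$. Then $(O,V)$ is ample for $\xi$.
\end{lemma}
\begin{proof}
A family over a disc $K$ is obtained from $\xi$ by isotopies supported in a
compact set $X$. If it lies in $\Gs_V$ over $K_0$, then it has good fibres
there in a compact set $Y$, which we may take to lie in $X$. Pulling back
by $\psi_t$ keeps these fibres good. It deforms the family into
$\Cs(\psi_1^*\xi,W_1^\circ)$, where we use the ampleness of $W_1$.
\end{proof}

\begin{proposition}\label{P:ample}
Let $W$ be a vertical solid torus with convex boundary. Suppose that
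$a_+<\delta$, or that $a_-<\delta'$, or that $a_+=\delta$ and $n_+\geq1$.
Then $W$ is ample.
\end{proposition}
\begin{proof}
Let $\xi_k$ be a family in $\Cs(\xi,W^\circ)$ over a disc $K$, having a
good fibre in $W^\circ$ for each $k\in K_0$. If $a_+<\delta$ or
$a_-<\delta'$, a single isotopy in a thin collar of $\del W$ creates a good
fibre for all $k$, without disturbing the given ones. So assume that
$$a_+=\delta\leq\delta'\leq a_-\quad\text{and}\quad n_+\geq1.$$
Then $m\geq2$, and we argue by induction on $m$.

Write $W=\{r\leq1\}$, where $r$ is the radius in the base disc. Foliate $W$
by standard meridian discs transverse to the fibres, and call these the
\emph{levels}. By Giroux flexibility and Lemma~\ref{L:exhaust}, we may
assume that $\del W$ is ruled by the boundaries of the levels.

\smallskip
\emph{Step 1: separating a good fibre from the boundary.}
Choose finitely many compact sets $P_i\subset K$, whose interiors cover
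$K_0$, and small discs $\Delta_i$ in the base, such that all fibres over
$\Delta_i$ are good for all $k\in P_i$. For each $i$ choose $z_i\in\Delta_i$
and $N+1$ thin shells $\{r\in J\}$ that meet $\Delta_i$ and lie in
$\{r>|z_i|\}$. We take all these shells, for all $i$, to be disjoint and to
miss all the points $z_i$.

Let $k\in P_i$. Each shell for $i$ contains a concentric torus through a
good fibre, of sign $s$ say. Perturb this torus to be convex. By
Lemma~\ref{L:min} it has $a_s'<a_s$, so $n_s'<n_s$ by
Lemma~\ref{L:nested}. Thus the shell contains a transverse meridian of sign
$s$ and defect less than $n_s$. An isotopy in the shell makes this meridian
a circle $r=r_0$ in a fixed level.

Patch these isotopies, for each $i$, with the shells as bands. The fibre
over $z_i$ stays good for $k\in P_i$. Now each $k\in K_0$ lies in the
interior of some $P_i$ and has a transverse circle $r=r_0>|z_i|$ in the
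fixed level, of sign $s$ and defect less than $n_s$. By compactness, the
same holds in all levels in some interval. Choose $N+1$ disjoint
subintervals of levels as new bands.

\smallskip
\emph{Step 2: choosing bypasses.}
Let $k\in K$ and choose a band. We find a convex meridian disc $D$ in this
band, bounded by a ruling curve, together with a lobe of $D$. If $k\notin
K_0$, any choice will do.

If $k\in K_0$, take a level in the band with its transverse circle from
Step~1. Perturb the level to a convex disc $D$ containing a Legendrian
approximation of this circle, which bounds a subdisc $D'$. Then $D'$ has
fewer regions of sign $s$ than $D$ has. So some region of $D$, and hence
some dividing arc, misses $D'$. The side of this arc away from $D'$
contains a lobe, and we choose that lobe. Its bypass lies in $\{r>|z_i|\}$.

Fix $r_1<1$ larger than all $|z_i|$, and put $V=\{r<r_1\}$. An isotopy
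supported near the bypass, inside the band, shrinks the bypass into
$\{r>r_1\}$. For parameters near $k$, we first apply a small isotopy in the
band, given by Gray's theorem, that makes the structure agree with $\xi_k$
near $D$. Then we apply the same shrinking isotopy.

If $k\notin K_0$, we take the neighbourhood of $k$ to miss $K_0$. If $k\in
K_0$, we take it inside $P_i$. We also take it so small that the Gray
isotopies keep the fibre over $z_{i'}$ good on $P_{i'}$, for every $i'$.

Patch these isotopies. At a parameter $k\in K_0$, each isotopy that is
applied comes with a point $z_i$. Choose the one with the smallest $|z_i|$.
Its fibre misses the supports of all the shrinking isotopies applied at
$k$, so it stays good. Thus the family lies in $\Gs_V$ over $K_0$.

\smallskip
\emph{Step 3: the induction.}
For each $k$, the active indices give disjoint convex discs $D_j$ for
$\xi_k$, with bypasses $b_j\subset\{r>r_1\}$. Let $O_k$ be the complement
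of these bypasses in $W^\circ$. Then $O_k\subset O_{k'}$ for $k'$ near $k$.

By Lemma~\ref{L:lobe}, each $D_j$ has a negative lobe. So by
Lemma~\ref{L:bypass}, any compact subset of $O_k$ lies inside a solid torus
$W'\subset O_k$ with convex boundary such that
$$m'<m,\qquad n_+'\leq n_+,\qquad p_+'\leq p_+.$$
By \eqref{E:add}, either $a_+'<\delta$, or $a_+'=\delta$ and
$n_+'=n_+\geq1$. Thus $W'$ satisfies the hypothesis of the proposition,
with a smaller value of $m$.

We can take $W'$ to contain $\overline V$ in its interior, and then
$W'\setminus V$ is a collar. So $W'$ is the image of a concentric vertical
solid torus in $V$ under an isotopy as in Lemma~\ref{L:exhaust}. By that
lemma and the inductive hypothesis, $(O_k,V)$ is ample for $\xi_k$.
Lemma~\ref{L:select} now deforms the family into $\Gs_V$ relative to $K_0$.
\end{proof}

For positive integers $\delta,\delta'$, let
$\Cs(\delta,\delta')\subset\Cs_\eps$ be the open set of structures that
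have a positive fibre of defect less than $\delta$, or a negative fibre of
defect less than $\delta'$.

\begin{proposition}\label{P:step}
If $1\leq\delta\leq\delta'$, then
$\Cs(\delta,\delta')\subset\Cs(\delta+1,\delta')$ is an equivalence.
\end{proposition}
\begin{proof}
Put $\Gs=\Cs(\delta,\delta')$, the set of structures with a good fibre. The
larger space is covered by $\Gs$ and the sets $U^\delta_{\{z\}}$. So it
suffices to show that $\Gs\cap U_S^\delta\subset U_S^\delta$ is an
equivalence for each $S$.

Take a family in $U_S^\delta$ that lies in $\Gs$ over $K_0$. There is a
finite set of fibres that contains a good one for each $k\in K_0$. Apply
Lemma~\ref{L:graph} away from these fibres. By Lemma~\ref{L:select}, it
remains to show that $\Gs\cap\Cs(\xi_k,O_k)\subset\Cs(\xi_k,O_k)$ is an
equivalence for each $k$. This is clear if there is a good fibre over an
active graph. So assume that $\xi_k$ is horizontal over all the active
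graphs.

Choose a large solid torus with convex boundary in each component of $O_k$,
as after Lemma~\ref{L:graph}. Each has $a_+\leq\delta$. If all of them had
$n_+=0$, Lemma~\ref{L:pure} would make $\xi_k$ horizontal without changing
it near the fibres over $S$. These fibres would then have defect $0$ by
Proposition~\ref{P:hor}, contrary to $\delta\geq1$. So one of the solid
tori has $n_+\geq1$, and it is ample by Proposition~\ref{P:ample}.

There are only finitely many components, so one component $O'$ contains
arbitrarily large solid tori of this kind. By Lemma~\ref{L:exhaust},
$(O',O')$ is ample.

Write $\Cs(\xi_k,O_k)=\Cs'\times\Cs''$, where the factors correspond to
$O'$ and to the other components. The part lying in $\Gs$ is a union of
open sets $(\Gs'\times\Cs'')\cup(\Cs'\times\Gs'')$, and $\Gs'\subset\Cs'$
is an equivalence. The intersection $\Gs'\times\Gs''$ is thus equivalent to
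the second set. So the union is equivalent to the first set, and hence to
$\Cs'\times\Cs''$.
\end{proof}

\begin{corollary}\label{C:susp}
The inclusion $\Cs^+\cup\Cs^-\subset\Cs_\eps$ is an equivalence. Hence
$\Cs_\eps$ is equivalent to the unreduced suspension of $\Cs^+\cap\Cs^-$.
\end{corollary}
\begin{proof}
By Proposition~\ref{P:step} and the same statement with co-orientations
reversed, all the inclusions in
$$\Cs^+\cup\Cs^-=\Cs(1,1)\subset\Cs(2,1)\subset\Cs(2,2)\subset
\Cs(3,2)\subset\cdots$$
are equivalences. The union of these spaces consists of the structures with
some transverse fibre.

Any family can be deformed into this union by patching, with thin vertical
solid tori as bands, because every knot has a transverse approximation. The
bands can be chosen to miss finitely many given fibres, so the deformation
stays in the union over $K_0$. This proves the first assertion. The second
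follows from Proposition~\ref{P:poles}.
\end{proof}

\section{The space of contact structures}

We can now prove the main results. Write $X=\Cs_\eps$ and $G_0=\ker\eps$.
For $\xi\in X$, the positive unit normal at $q$ has the form $q\,\nu(q)$
for a map $\nu\colon S^3\to S^2$. For $\xi_u$ this map is the constant $u$.

\begin{proof}[Proof of Theorem~\ref{T:char}]
Suppose first that $V_\eps\neq0$. By Corollary~\ref{C:susp}, $X$ is
equivalent to the suspension of $Y=\Cs^+\cap\Cs^-$. We consider the
possible dimensions of $V_\eps$ in turn.

\smallskip
\emph{Dimension $1$.} The group $\rho(G_0)$ is non-trivial, for otherwise
$V_\eps$ would have dimension $0$, $2$ or $3$. It consists of rotations
about $u_0$. The tangent bundle of $S^3/G_0$ is therefore the sum of a
trivial line and a flat complex line bundle $L$ with non-trivial holonomy.
Since $H^2(S^3/G_0;\Z)\cong\operatorname{Hom}(G_0,S^1)$, we have
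$c_1(L)\neq0$. This class is the first obstruction to a homotopy between
the plane fields $\xi_{u_0}$ and $\xi_{-u_0}$. So $Y$ is empty, and $X$ has
two contractible components, containing $\xi_{u_0}$ and $\xi_{-u_0}$.

\smallskip
In the next two cases $S(V_\eps)$ is connected, so $Y$ is non-empty. Then
$X$ is equivalent to a wedge of circles and a space $X'$, where $X'$ is the
suspension of a connected complex. The group $\pi_1(X)$ is free, and the
universal cover $\widetilde X$ is equivalent to a wedge of copies of $X'$
indexed by $\pi_1(X)$. We use the principle that orbits of group actions
give central elements; see Gottlieb~\cite{Go}.

\smallskip
\emph{Dimension $2$.} Here $\rho(G_0)=1$, and every $g\notin G_0$ acts as
the half-turn about a unit vector $w$ normal to $V_\eps$. So $\nu(gq)$ is
the mirror image of $\nu(q)$ in the plane $V_\eps$.

We claim that the loop $S(V_\eps)$ is essential in $X$. Given a
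null-homotopy, evaluation of $\nu$ at $q$ gives a disc in $S^2$ bounded by
the equator. Moving $q$ to $gq$ gives a homotopy, relative to the boundary,
from this disc to its mirror image. This is impossible, because the disc
and its mirror image together form a sphere of odd degree.

Right multiplication by $e^{tw}$ commutes with $G$ and defines a circle
action on $X$. An orbit of this action traverses $S(V_\eps)$ twice. The
class of an orbit is central in $\pi_1(X)$, and its deck transformation is
homotopic to the identity of $\widetilde X$. This class is non-trivial in a
free group, so $\pi_1(X)\cong\Z$. The deck transformation shifts the copies
of $X'$ and acts trivially on homology. So $X'$ is acyclic, and hence
contractible. Thus $X$ is equivalent to a circle.

To see that the loop generates $\pi_1(X)$, let $\alpha_u$ be the form dual
to $q\mapsto qu$. Let $h$ be a small function on $B$ taking both signs. The
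loop is homotopic to $u\mapsto\ker(\alpha_u+h\alpha_{u_0})$. A fibre on
which $h>0$ is positive whenever $\langle u,u_0\rangle\geq0$, and by
continuity it has defect $0$. So one half of this loop lies in $\Cs^+$, and
similarly the other half lies in $\Cs^-$. Since $Y$ has two components, an
essential loop of this form is a generator.

\smallskip
\emph{Dimension $3$.} Here $\rho(G)=1$, and $S^3$ acts on $X$ by right
multiplication. The action lifts to $\widetilde X$. The sphere
$S^2=S(V_\eps)$ lifts to an orbit, and the orbit map $S^3\to S^2$ is the
Hopf map. Evaluation of $\nu$ at $1$ retracts $\widetilde X$ onto this
sphere.

Take coefficients in any field. By the Bott--Samelson theorem, the
Pontryagin ring $H_*(\Omega\widetilde X)$ is the tensor algebra on the
reduced homology of $\widetilde X$, shifted down by one degree. It contains
the polynomial ring $H_*(\Omega S^2)$ on a generator $\zeta$ of degree $1$.
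The Hopf map sends a generator of $H_2(\Omega S^3)$ to $\pm\zeta^2$. The
action gives a loop map
$\Omega S^3\times\Omega\widetilde X\to\Omega\widetilde X$, so $\zeta^2$ is
central. In a tensor algebra this is possible only if $\zeta$ is the sole
generator.

Thus the reduced homology of $\widetilde X$ is one-dimensional over every
field. Hence $\pi_1(X)$ is trivial, and $S^2\to X$ is a homology
isomorphism of simply connected spaces. It is therefore an equivalence.

\smallskip
\emph{Dimension $0$.} We must show that $X$ is empty. Suppose that $\xi\in
X$. We apply the cases already proved to subgroups of $G$, with the trivial
homomorphism.

Suppose first that $\rho(G_0)\neq1$. Let $u$ span the axis of a non-trivial
element, and let $H\subset G_0$ be the stabiliser of $u$. The space of
$H$-invariant co-oriented tight structures has two components, containing
$\xi_u$ and $\xi_{-u}$. We may assume that $\xi$ lies in the first. If
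$g\in G$ satisfies $\rho(g)u=\pm u$, then $g$ normalises $H$ and acts on
this space. Since $g_*\xi=\eps(g)\xi$, it follows that $\rho(g)u=\eps(g)u$.

In particular, no element of $\rho(G_0)$ reverses the axis of a non-trivial
element of $\rho(G_0)$. By the classification of finite subgroups of
$SO(3)$, the group $\rho(G_0)$ is cyclic. It is normal in $\rho(G)$, so its
axis is preserved by all of $G$. Hence $u\in V_\eps$, a contradiction.

Now suppose that $\rho(G_0)=1$. As $V_\eps=0$, the homomorphism $\eps$ is
non-trivial and $\rho(G)=1$. For $g\notin G_0$, the map
$\eta\mapsto-g_*\eta$ is an involution of the space of $G_0$-invariant
co-oriented tight structures, and it fixes $\xi$. The inclusion of $S^2$ in
this space is an equivalence, and it is equivariant for the antipodal map.
So the homotopy quotient of the space is equivalent to $\RP^2$. The fixed
point gives a map $\RP^\infty\to\RP^2$ that is an isomorphism on $\pi_1$.
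This is impossible, as mod $2$ cohomology shows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:main} and~\ref{T:cont}]
The space of universally tight positive contact structures on $M$ is the
quotient of $\coprod_\eps\Cs_\eps$ by the free involution that reverses
co-orientations. The corresponding quotient of $\coprod_\eps S(V_\eps)$ is
$(\RP^2)^{\rho(G)}$. So Theorem~\ref{T:main} follows from
Theorem~\ref{T:char}.

Now let $\xi$ be linear. By Gray's theorem, the orbit map from $\Diff^+(M)$
to the space of universally tight structures is a fibration onto a union of
components, with fibre $\Cont(M,\xi)$. The right multiplications that
commute with $G$ act transitively on each component of $(\RP^2)^{\rho(G)}$.
So the orbit map from $\Isom^+(M)$ to $(\RP^2)^{\rho(G)}$ is also a
fibration onto a union of components, with fibre $\Isom(M,\xi)$.

The generalised Smale conjecture \cite{Ha2,HKMR,BK1,BK2} states that
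$\Isom(M)\subset\Diff(M)$ is a homotopy equivalence. So the inclusion of
the second fibration in the first is an equivalence on total spaces, and by
Theorem~\ref{T:main} it is an equivalence on bases. It is therefore an
equivalence on fibres, which proves Theorem~\ref{T:cont}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK1} R. Bamler and B. Kleiner, \emph{Ricci flow and diffeomorphism
groups of $3$-manifolds}, J. Amer. Math. Soc. \textbf{36} (2023), 563--589.

\bibitem{BK2} R. Bamler and B. Kleiner, \emph{Ricci flow and
contractibility of spaces of metrics}, arXiv:1909.08710.

\bibitem{EM} Y. Eliashberg and N. Mishachev, \emph{The space of tight
contact structures on $\R^3$ is contractible}, arXiv:2108.09452.

\bibitem{EH} J. Etnyre and K. Honda, \emph{Knots and contact geometry I:
torus knots and the figure eight knot}, J. Symplectic Geom. \textbf{1}
(2001), 63--120.

\bibitem{FMP} E. Fern\'andez, J. Mart\'inez-Aguinaga and F. Presas,
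\emph{Spaces of tight contact structures in dimension $3$},
arXiv:2012.14948.

\bibitem{Ga} S. Gadgil, \emph{Contact structures on elliptic
$3$-manifolds}, arXiv:math/0112271.

\bibitem{Gh} P. Ghiggini, \emph{On tight contact structures with negative
maximal twisting number on small Seifert manifolds}, Algebr. Geom. Topol.
\textbf{8} (2008), 381--396.

\bibitem{GLS} P. Ghiggini, P. Lisca and A. Stipsicz, \emph{Tight contact
structures on some small Seifert fibered $3$-manifolds}, Amer. J. Math.
\textbf{129} (2007), 1403--1447.

\bibitem{Gi1} E. Giroux, \emph{Convexit\'e en topologie de contact},
Comment. Math. Helv. \textbf{66} (1991), 637--677.

\bibitem{Gi2} E. Giroux, \emph{Structures de contact en dimension trois et
bifurcations des feuilletages de surfaces}, Invent. Math. \textbf{141}
(2000), 615--689.

\bibitem{Gi3} E. Giroux, \emph{Structures de contact sur les vari\'et\'es
fibr\'ees en cercles au-dessus d'une surface}, Comment. Math. Helv.
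\textbf{76} (2001), 218--262.

\bibitem{Go} D. Gottlieb, \emph{Evaluation subgroups of homotopy groups},
Amer. J. Math. \textbf{91} (1969), 729--756.

\bibitem{Ha1} A. Hatcher, \emph{Homeomorphisms of sufficiently large
$P^2$-irreducible $3$-manifolds}, Topology \textbf{15} (1976), 343--347.

\bibitem{Ha2} A. Hatcher, \emph{A proof of the Smale conjecture,
$\Diff(S^3)\simeq O(4)$}, Ann. of Math. \textbf{117} (1983), 553--607.

\bibitem{Ho} K. Honda, \emph{On the classification of tight contact
structures I}, Geom. Topol. \textbf{4} (2000), 309--368.

\bibitem{HKMR} S. Hong, J. Kalliongis, D. McCullough and J. H. Rubinstein,
\emph{Diffeomorphisms of elliptic $3$-manifolds}, Lecture Notes in Math.
\textbf{2055}, Springer, 2012.

\bibitem{JN} M. Jankins and W. Neumann, \emph{Rotation numbers of products
of circle homeomorphisms}, Math. Ann. \textbf{271} (1985), 381--400.

\bibitem{Mc} M. McCord, \emph{Singular homology groups and homotopy groups
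of finite topological spaces}, Duke Math. J. \textbf{33} (1966), 465--474.

\bibitem{Mi} H. Min, \emph{The contact mapping class group and rational
unknots in lens spaces}, arXiv:2207.03590.

\bibitem{Sc} P. Scott, \emph{The geometries of $3$-manifolds}, Bull. London
Math. Soc. \textbf{15} (1983), 401--487.

\bibitem{Us} V. Uspenskij, \emph{A selection theorem for $C$-spaces},
Topology Appl. \textbf{85} (1998), 351--374.

\bibitem{Wu} H. Wu, \emph{Legendrian vertical circles in small Seifert
spaces}, Commun. Contemp. Math. \textbf{8} (2006), 219--246.

\end{thebibliography}

\end{document}
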